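\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\title{Motives and K3 Partners of Surfaces of Geometric Genus One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \A {\mathbb A}
\newcommand \C {\mathbb C}
\newcommand \F {\mathbb F}
\newcommand \K {\mathcal K}
\newcommand \LL {\mathbb L}
\newcommand \cL {\mathcal L}
\newcommand \OO {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\DeclareMathOperator \Hom {Hom}
\DeclareMathOperator \Spec {Spec}
\DeclareMathOperator \CH {CH}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A surface with $p_g=1$ has the transcendental lattice of a K3 surface, and the Hodge conjecture predicts that an algebraic cycle is responsible. We construct the K3 surface and the cycle for every surface with $p_g=1$ whose minimal model has $K^2\le1$, and for the regular surfaces with $K^2=2$ and torsion $\Z/2$. The cycle is an isomorphism of transcendental Chow motives.

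The construction also works in positive characteristic. It proves the Birch and Swinnerton-Dyer conjecture for all elliptic curves of height one over global function fields of genus one, in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces with a single holomorphic 2-form occur in every non-negative Kodaira dimension, but their periods all look like those of a K3 surface. The resemblance has been pursued in both Hodge theory and arithmetic, mostly without any geometric link to an actual K3 surface.

\subsection*{Hodge theory}
Let $S$ be a smooth complex projective surface with $p_g=1$. Morrison \cite{morrison} showed that its transcendental lattice $T(S)$ is Hodge isometric to that of a K3 surface $Y$. The Hodge conjecture says that such an isometry is algebraic. More strongly, one expects an isomorphism
\begin{equation}\label{partner}\tag{$*$}
t(S)\ \cong\ t(Y)
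\end{equation}
between the transcendental parts of the Chow motives.

This is known in several cases where the K3 surface is visible. For an abelian surface it is the Kummer surface, and for an elliptic surface over $\P^1$ it is the Jacobian fibration \cite{bkl}. The surfaces of Kynev \cite{kynev} and Todorov \cite{todorov2} are double covers of nodal K3 surfaces. Laterveer \cite{lat1,lat2} has treated those with $K^2=1$, and those with $K^2=2$ and torsion $\Z/2$.

These double covers are special, however. They form 12-dimensional loci in moduli spaces of dimensions 18 and 16 respectively \cite{catanese,todorov1,cd}, and the involution does not survive a general deformation. There is also no evident K3 surface attached to the 10-dimensional family of elliptic surfaces with $p_g=q=1$, whose periods were studied by Engel, Greer and Ward \cite{egw}.

\subsection*{Arithmetic}
Artin and Swinnerton-Dyer \cite{asd} proved the Tate conjecture for elliptic K3 surfaces over finite fields. The other non-isotrivial Jacobian elliptic surfaces with $p_g=1$ come from elliptic curves of \emph{height one}, that is, with minimal discriminant of degree 12, over function fields of genus one.

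Hamacher, Yang and Zhao \cite{hyz} used the Kuga--Satake construction to prove the Birch and Swinnerton-Dyer conjecture for these curves when $p\ge5$ and all fibres are irreducible. They also proved the Tate conjecture for a class of surfaces with $p_g=K^2=1$ when $p\ge5$. Guo and Yang \cite{gy} removed the condition on the fibres for $p\ge11$.

\subsection{Our results}
We find the missing K3 surfaces for all three families.

\begin{thm}\label{MAIN}
Let $S$ be a minimal smooth complex projective surface with $p_g=1$. Suppose that either
\begin{enumerate}
\item $K_S^2\le1$, or
\item $K_S^2=2$, $q=0$, and the torsion subgroup of $H^2(S,\Z)$ is $\Z/2$.
\end{enumerate}
Then \eqref{partner} holds for some projective K3 surface $Y$.
\end{thm}

\noindent Case (1) includes every surface with $p_g=1$ that is not of general type. We do not prove \eqref{partner} for the remaining surfaces of general type; see Section \ref{outlook}.

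A recent preprint \cite{openai} proves the Hodge conjecture for all finite products of projective K3 surfaces. Together with Theorem \ref{MAIN} it gives the following. Nothing else in the paper depends on that preprint.

\begin{thm}\label{HODGE}
Let $S_1,\dotsc,S_n$ be surfaces as in Theorem \ref{MAIN}. If $n=2$, or if all the $S_i$ are regular, then the Hodge conjecture holds for $S_1\times\dotsb\times S_n$.
\end{thm}

Our K3 surfaces are given by explicit equations, which make sense modulo $p$. This reduces the following statements to the theorem of Artin and Swinnerton-Dyer.

\begin{thm}\label{TATE}
Let $\F$ be a finite field.
\begin{enumerate}
\item Let $C$ be a smooth projective curve of genus one over $\F$, and let $E$ be an elliptic curve of height one over $\F(C)$. Then the Tate--Shafarevich group of $E$ is finite, and $E$ satisfies the Birch and Swinnerton-Dyer conjecture.
\item Suppose that $\F$ has odd characteristic. Let $X\subset\P(1,2,2,3,3)$ be a geometrically integral complete intersection of two sextics over $\F$, disjoint from the line $\P(3,3)$. Then any resolution of $X$ satisfies the Tate conjecture.
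\end{enumerate}
\end{thm}

\noindent Part (1) has no restriction on the characteristic or on the singular fibres. Over $\C$, the complete intersections in part (2) include the canonical models of all surfaces with $p_g=K^2=1$.

\subsection{Strategy}
In each of the three families, $S$ is birational to a four-sheeted cover of the plane, with equations
\begin{equation}\label{conics}
Q_1:=z_1^2+2az_2+f=0,\qquad Q_2:=z_2^2+2bz_1+g=0.
\end{equation}
Here $a,b,f,g$ are functions on the plane. Following Recillas's trigonal construction for curves \cite{recillas}, we trade the four points of a fibre for the six lines joining them. These lines make up the singular conics $Q_1-\lambda Q_2$, which occur where
\begin{equation}\label{D}
D:=a^2+\lambda f-\lambda^2g-\lambda^3b^2
\end{equation}
vanishes.

Two things then happen. For fixed $\lambda$, the curve $D=0$ in the plane has genus one. And the two lines of a singular conic are separated by $\sqrt\lambda$, which is constant along that curve. So $Y$ is the quadratic twist by $\lambda$ of the Jacobian of $D=0$.

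Section \ref{prelim} collects what we need about motives and curves of genus one, and Section \ref{construction} carries out the construction. We apply it over $\C$ in Section \ref{complex} and over finite fields in Section \ref{finite}, where characteristic 2 needs its own calculation.

\subsection*{Notation}
We write $k$ for an algebraically closed field. Chow groups and motives have rational coefficients, and $\LL$ is the Lefschetz motive. If an involution acts on a motive $M$ then $M^-$ denotes its anti-invariant part. An \emph{elliptic K3 surface} has a section and smooth generic fibre.

\section{Motives of function fields}\label{prelim}

\subsection{The transcendental motive}
Let $S$ be a smooth projective surface over $k$, with Picard number $\rho$. We use the following results of Kahn, Murre and Pedrini \cite[\S\S7.2, 7.4]{kmp}.

There is a decomposition $h^2(S)=t(S)\oplus\LL^{\oplus\rho}$. The cohomology of $t(S)$ is the orthogonal complement of the divisor classes in $H^2$, and there are no non-zero morphisms between $t(S)$ and $\LL$ in either direction. A class in $\CH^2(S\times S')$ induces a morphism $t(S)\to t(S')$, compatibly with composition. This morphism is zero if the class is represented by a cycle none of whose components dominates both factors.

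In particular $t(S)$ depends only on the function field $L=k(S)$. We denote it by $t(L)$, and extend the notation additively to finite products of fields. Computing correspondences at the generic point gives:

\begin{enumerate}
\item[(a)] For a finite extension $L\subset L'$, pullback makes $t(L)$ a direct summand of $t(L')$. It is $t(L')^G$ if the extension is Galois with group $G$. It is all of $t(L')$ if the extension is purely inseparable.
\item[(b)] If $S$ is dominated by a ruled surface then $t(S)=0$.
\end{enumerate}

Statement (b) applies when $S$ is fibred over a curve and the components of the geometric generic fibre are rational. It also applies to any integral surface of degree at most 3 in $\A^3$, since such a surface is rational or a cone.

\subsection{Quartic extensions}
Let $F$ be a rational function field in two variables over $k$, and let $L/F$ be a separable extension of degree 4. The Galois group of $F$ permutes the six two-element subsets of $\Hom_F(L,F^{\rm sep})$. Let $L_6$ be the corresponding \'etale $F$-algebra. Taking complements of subsets defines an involution of $L_6$.

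\begin{lem}\label{four}
We have $t(L)\cong t(L_6)^-$.
\end{lem}

\begin{proof}
Let $M/F$ be the Galois closure of $L$, with group $G$. By (a), the \'etale algebra attached to a finite $G$-set $\Omega$ has transcendental motive $(t(M)\otimes\Q^\Omega)^G$.

Write $\Q^4=\Q\oplus V$, where $V=\{\sum v_i=0\}$. Since $t(M)^G=t(F)=0$, we have $t(L)=(t(M)\otimes V)^G$. The $G$-equivariant map
\begin{equation}\label{pairs}
V\longrightarrow\Q^6,\qquad (v_i)\longmapsto(v_i+v_j)_{\{i,j\}}
\end{equation}
is injective. Its image is anti-invariant because $v_1+v_2=-(v_3+v_4)$, and so on. Both $V$ and $(\Q^6)^-$ have dimension 3, so \eqref{pairs} identifies them.
\end{proof}

Suppose that $\Spec L$ is the intersection of two conics in $\P^2_F$. No three of its four geometric points are collinear, as the line through them would lie on both conics. So the pencil has exactly three singular members, each a pair of distinct lines. Then $\Spec L_6$ parametrises these six lines, and the involution exchanges the two lines in each singular conic.

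\subsection{Curves of genus one}
Let $\K$ be the function field of a curve over $k$. Let $\Gamma$ be a smooth projective curve of genus one over $\K$, with Jacobian $J$. The first part of the next lemma goes back to Bloch, Kas and Lieberman \cite{bkl}.

\begin{lem}\label{twist}
We have $t(\K(\Gamma))\cong t(\K(J))$. Moreover, let $\K'/\K$ be a separable quadratic extension with involution $\sigma$, and let $J^\sigma$ be the corresponding quadratic twist of $J$. Then
\[ t(\K'(\Gamma))^-\ \cong\ t(\K(J^\sigma)). \]
\end{lem}

\begin{proof}
Choose a divisor $H$ of degree $d>0$ on $\Gamma$. The map $\varphi\colon\Gamma\to J$ given by $x\mapsto dx-H$ is finite and flat of degree $d^2$, so $\varphi_*\varphi^*=d^2$. For a geometric point $x$, the divisor $\varphi^*\varphi_*x-d^2x$ has degree zero and is supported on $x+J[d]$, so its class is torsion. Taking $x$ to be the generic point shows that $\varphi^*\varphi_*=d^2$ on $t(\K(\Gamma))$. This proves the first claim.

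The same map over $\K'$ gives a $\sigma$-equivariant isomorphism $t(\K'(\Gamma))\cong t(\K'(J))$. Since $(x)+(-x)\sim2(0)$, the automorphism $[-1]$ acts on $t(\K'(J))$ as $-1$. So the anti-invariants of $\sigma$ are the invariants of $[-1]\circ\sigma$. The fixed field of this involution is $\K(J^\sigma)$, and we conclude by (a).
\end{proof}

\subsection{Equations for Jacobians}\label{models}
By a \emph{model} we mean either a ternary cubic, or an equation $Z^2+PZ=R$ in which $P$ and $R$ are binary forms of degrees 2 and 4. If its discriminant vanishes then all its geometric components are rational. Otherwise it is a smooth curve of genus one. A linear change of coordinates multiplies the discriminant by a non-zero scalar.

There are explicit integral polynomials $A_i$ in the coefficients of a model such that
\begin{equation}\label{weier}
y^2+A_1xy+A_3y=x^3+A_2x^2+A_4x+A_6
\end{equation}
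has the same discriminant as the model, and is its Jacobian when this discriminant is non-zero. This holds in every characteristic; see \cite{arvt} for cubics and \cite[\S2]{cfs} for both types. We need only two homogeneity properties of the formulas.

\begin{enumerate}
\item[(H1)] Each monomial in $A_i$ has degree $i$, where coefficients of $R$ count twice.
\item[(H2)] Fix a homogeneous coordinate $\xi$, and weight each coefficient of the model by the exponent of $\xi$ in the corresponding monomial. Then each monomial in $A_i$ has weight $i$.
\end{enumerate}

Finally, consider an elliptic curve over $k(\lambda)$ whose minimal discriminant has degree at most 24. Its minimal elliptic surface is a product with $\P^1$, a rational surface, or a K3 surface, according as the degree is 0, 12 or 24. In the first two cases the transcendental motive vanishes. The bound holds, for instance, if the curve has an equation \eqref{weier} with $A_i\in k[\lambda]$ of degree at most $2i$.

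\section{Construction of the K3 surface}\label{construction}

In this section the characteristic of $k$ is not 2.

\subsection{The pencil of conics}
Let $U$ be a non-empty affine open subset of $\A^2$, with function field $F$, and let $a,b,f,g$ be regular functions on $U$. Suppose that the equations \eqref{conics} define a field
\[ L=F[z_1,z_2]/(Q_1,Q_2). \]
We regard the zero locus of \eqref{D} as a curve in $U_{k(\lambda)}$.

\begin{prop}\label{pencil}
Suppose that $t(F(\sqrt{-f}))=t(F(\sqrt{-g}))=0$.
\begin{enumerate}
\item If all geometric components of the curve $D=0$ are rational, then $t(L)=0$.
\item Suppose that $D=0$ is birational to a smooth curve $\Gamma$ of genus one. Let $Y\to\P^1$ be the minimal elliptic surface whose generic fibre is the quadratic twist by $\lambda$ of the Jacobian of $\Gamma$. Then $t(L)$ is either zero or isomorphic to $t(Y)$.
\end{enumerate}
\end{prop}

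\begin{proof}
The two conics do not meet at infinity, so $L/F$ has degree 4 and is therefore separable. By Lemma \ref{four}, the motive $t(L)$ is a sum of contributions, one for each Galois orbit of singular conics in the pencil.

The conic $Q_1$ is singular only if $a=0$. Its lines are then $z_1=\pm\sqrt{-f}$, so it contributes nothing. The same holds for $Q_2$. For $\lambda\ne0$ we complete squares:
\[ Q_1-\lambda Q_2=(z_1-\lambda b)^2-\lambda(z_2-a/\lambda)^2+D/\lambda. \]
This conic is singular exactly when $\lambda$ is a root of $D$, and its lines are then
\[ z_1-\lambda b=\mu\,(z_2-a/\lambda),\qquad\mu^2=\lambda. \]
So a non-zero root $\lambda\in F^{\rm sep}$ contributes
\begin{equation}\label{contribution}
t\big(F(\lambda)[\mu]/(\mu^2-\lambda)\big)^-,
\end{equation}
where the involution is $\mu\mapsto-\mu$.

If $\lambda\in k$ then the algebra in \eqref{contribution} is $F\times F$, and the contribution vanishes. Otherwise $\lambda$ is transcendental over $k$, and $F(\lambda)$ is the function field of a component of the curve $D=0$ over $k(\lambda)$. Different Galois orbits of roots give different components.

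In case (1) all the contributions vanish by (b). In case (2) there is at most one orbit of non-constant roots. If there is one, it contributes $t(k(\mu)(\Gamma))^-$, which is $t(Y)$ by Lemma \ref{twist}.
\end{proof}

\subsection{Intersections of two sextics}\label{sextics}
Let $x_0,y_1,y_2,z_1,z_2$ be coordinates on $\P(1,2,2,3,3)$. Let $X$ be an integral complete intersection of two sextics which misses the line $x_0=y_1=y_2=0$.

On this line the sextics restrict to two binary quadratic forms without a common zero. After linear changes we may take these to be $z_1^2$ and $z_2^2$. Completing the square removes the terms linear in $z_1$ from the first equation, and those linear in $z_2$ from the second. So in the chart $x_0=1$ the surface $X$ is given by \eqref{conics}, with
\begin{equation}\label{degrees}
a,b,f,g\in k[y_1,y_2],\qquad\deg a,\deg b\le1,\qquad\deg f,\deg g\le3.
\end{equation}

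\begin{thm}\label{key}
Let $L$ be the function field of an integral surface given by \eqref{conics} and \eqref{degrees}. Then $t(L)$ is either zero or isomorphic to $t(Y)$ for an elliptic K3 surface $Y$.
\end{thm}

\begin{proof}
The surfaces $z^2+f=0$ and $z^2+g=0$ have degree at most 3, so Proposition \ref{pencil} applies. Homogenise $a,b$ to linear forms and $f,g$ to cubic forms, using a new variable $u$. Then $D$ becomes the ternary cubic
\begin{equation}\label{cubic}
ua^2+\lambda f-\lambda^2g-\lambda^3ub^2.
\end{equation}
We may assume that it is smooth over $k(\lambda)$ and that $t(L)\cong t(Y)$, with $Y$ as in the proposition. It remains to show that the minimal discriminant of $Y$ has degree at most 24.

The discriminant $\Delta$ of \eqref{cubic} has degree 12 in the coefficients, so it is a section of $\OO_{\P^1}(36)$. Away from $0$ and $\infty$ the twist is unramified, so there the order of the minimal discriminant of $Y$ is at most that of $\Delta$.

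At $\lambda=0$, choose coordinates on $\P^2_k$ in which $a$ is a multiple, possibly zero, of a coordinate $\xi$. A monomial in \eqref{cubic} with $\xi$-exponent $e\le1$ has coefficient divisible by $\lambda$. Thus for every $e$ the coefficient vanishes to order at least $1-e/2$. By (H1) and (H2), the polynomial $A_i$ vanishes to order at least $i-i/2=i/2$.

Completing the square in \eqref{weier} gives an equation $y^2=x^3+B_2x^2+B_4x+B_6$ with $\lambda^{i/2}\mid B_i$. Therefore
\[ y^2=x^3+\lambda^{-1}B_2\,x^2+\lambda^{-2}B_4\,x+\lambda^{-3}B_6 \]
is an equation for the twist which is integral at $0$. Its discriminant is $\lambda^{-6}\Delta$.

The same argument, with $b$ and $1/\lambda$ in place of $a$ and $\lambda$, applies at $\infty$. So the minimal discriminant of $Y$ has degree at most $36-6-6=24$.
\end{proof}

\subsection{Elliptic curves of height one}\label{heightone}
Let $C$ be a curve of genus one over $k$, and let $E$ be an elliptic curve of height one over $k(C)$. The fundamental line bundle $\cL$ of its minimal elliptic surface has degree 1, so $\cL=\OO_C(o)$ for a point $o$. As $H^1(\cL^j)=0$ for $j>0$, there is a global Weierstrass equation for $E$ with coefficients $a_i\in H^0(\OO_C(i\cdot o))$.

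Let $s,w$ be Weierstrass coordinates on $(C,o)$, with poles of orders 2 and 3. Then
\begin{equation}\label{coeffs}
\begin{gathered}
a_1\in k,\qquad a_2\in\langle1,s\rangle,\qquad a_3\in\langle1,s,w\rangle,\\
a_4\in\langle1,s,s^2,w\rangle,\qquad a_6\in\langle1,s,s^2,s^3,w,sw\rangle.
\end{gathered}
\end{equation}
This much is also true in characteristic 2.

In other characteristics we may take $a_1=a_3=0$, and write $C$ as $w^2+g(s)=0$ with $g$ cubic. By \eqref{coeffs} the equation of $E$ becomes
\[ y^2+2a(x,s)\,w+f(x,s)=0,\qquad\deg a\le1,\quad\deg f\le3. \]
These two equations have the form \eqref{conics} and \eqref{degrees}, with $b=0$. So Theorem \ref{key} applies to the elliptic surface of $E$.

\section{Complex surfaces}\label{complex}

Over $\C$ the motive $t(S)$ determines $p_g(S)$. In particular it is non-zero when $p_g=1$.

\begin{proof}[Proof of Theorem \ref{MAIN}]
We go through the classification.

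\smallskip
{\bf Kodaira dimension 0.} Here $S$ is a K3 surface or an abelian surface. On an abelian surface, $[-1]$ acts trivially on $h^2$ \cite{dm}. So by (a) we may take $Y$ to be the Kummer surface.

\smallskip
{\bf Kodaira dimension 1.} By Lemma \ref{twist} we may replace $S$ by its Jacobian fibration $J\to C$. Let $\gamma$ be the genus of $C$, and let $\cL$ be the fundamental line bundle. Then $\deg\cL\ge0$ and $h^0(K_C\otimes\cL)=1$. By Riemann--Roch there are four possibilities.

If $\gamma=0$ and $\deg\cL=2$, then $J$ is a K3 surface. If $\gamma=1$ and $\cL$ is trivial, then $J$ is an abelian surface. If $\gamma=1$ and $\deg\cL=1$, we apply Section \ref{heightone}.

In the last case $\gamma=2$ and $\cL$ is non-trivial of degree 0. Then
\[ J=(E\times\widetilde C)/\mu_n,\qquad n\in\{2,3,4,6\}, \]
where $\mu_n$ acts faithfully on an elliptic curve $E$ fixing the origin, and $\widetilde C\to C$ is a connected \'etale $\mu_n$-cover. Let $P$ be the isogeny factor of the Jacobian of $\widetilde C$ on which $\mu_n$ acts through primitive characters. Each such character has multiplicity $2\gamma-2=2$ in $H^1(\widetilde C,\C)$. We claim that
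\[ h^1(P)\cong h^1(E')\otimes\Q(\zeta_n) \]
for an elliptic curve $E'$, with $\mu_n$ acting on the second factor.

For $n=2$ take $E'=P$. For $n>2$, the hyperelliptic involution acts as $-1$ on $H_1(C,\Z)$ and has a fixed point. So it lifts to an involution of $\widetilde C$ which inverts $\mu_n$. The group algebra of the resulting dihedral group acts on the abelian surface $P$, up to isogeny, through $\operatorname{End}_\Q(\Q(\zeta_n))=M_2(\Q)$. The claim follows.

Since $h^1(E)$ is a module over $\Q(\zeta_n)$, we deduce that
\[ \big(h^1(E)\otimes h^1(\widetilde C)\big)^{\mu_n}\cong h^1(E)\otimes h^1(E'). \]
Up to copies of $\LL$, the left side is $t(J)$ and the right side is $t(E\times E')$. There are no morphisms between these motives and $\LL$, so $t(J)\cong t(E\times E')$. We take $Y$ to be the Kummer surface of $E\times E'$.

\smallskip
{\bf General type, $K_S^2=1$.} By Catanese \cite{catanese} and Todorov \cite{todorov1}, the canonical model of $S$ is an intersection of two sextics in $\P(1,2,2,3,3)$ of the form described in Section \ref{sextics}. So Theorem \ref{key} applies.

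\smallskip
{\bf General type, $K_S^2=2$, torsion $\Z/2$.} Catanese and Debarre \cite[\S2]{cd} show that the canonical model of the \'etale double cover of $S$ is an intersection of two quartics in $\P(1,1,1,2,2)$. In the chart $x_0=1$ their equations are \eqref{conics}, where $a,b$ are linear forms in $x_1,x_2$ and $f,g$ are even polynomials of degree at most 4. The covering involution changes the signs of $x_1,x_2,z_1,z_2$.

Divide both equations by $x_1^2$, and use the invariant coordinates
\[ r=x_2/x_1,\qquad v=x_1^{-2},\qquad z_1/x_1,\qquad z_2/x_1. \]
This presents $\C(S)$ by equations \eqref{conics} over $F=\C(r,v)$. Now $a,b\in\C[r]$ have degree at most 1, while $f$ and $g$ have the form
\begin{equation}\label{laurent}
d_0v+d_2(r)+d_4(r)/v,\qquad\deg d_j\le j.
\end{equation}

We check the hypothesis of Proposition \ref{pencil}. Adjoin to $F$ a square root $z$ of a function \eqref{laurent}. If $d_0=0$ the resulting surface is ruled. If $d_0\ne0$ it is given by
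\[ (vz)^2=d_0v^3+d_2v^2+d_4v, \]
which is a Weierstrass cubic over $\C(r)$. This cubic is either singular or has minimal discriminant of degree at most 12. So in every case the transcendental motive vanishes.

The function $D$ also has the form \eqref{laurent}, now with coefficients in $\C(\lambda)$. If its coefficient $d_0$ vanishes then all components of $D=0$ are rational. Otherwise $D=0$ is the curve
\[ (2d_0v+d_2)^2=d_2^2-4d_0d_4, \]
whose right side has degree at most 4 in $r$. So Proposition \ref{pencil} gives $t(S)\cong t(Y)$ for a minimal elliptic surface $Y\to\P^1$ with a section. Since $p_g(Y)=1$, it is a K3 surface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HODGE}]
Write $t(S_i)\cong t(Y_i)$. The motive of a regular surface is the sum of its transcendental motive and powers of $\LL$. So if the $S_i$ are regular, the motive of their product is a sum of Tate twists of summands of motives of products of the $Y_i$. The Hodge conjecture holds for these products by \cite{openai}.

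For $n=2$ we need only consider classes of degree 4. Those in $H^2\otimes H^2$ are handled as above. Those in $H^0\otimes H^4$ and $H^4\otimes H^0$ are multiples of fibres. Those in $H^1\otimes H^3$ and $H^3\otimes H^1$ come from divisor classes in $H^1\otimes H^1$, by the hard Lefschetz theorem.
\end{proof}

\begin{rmk*}
For the three families handled by Proposition \ref{pencil}, the algebraicity of Morrison's isometry does not need \cite{openai}. The map \eqref{pairs} multiplies the standard quadratic form by 2, so the isomorphism of Lemma \ref{four} multiplies intersection forms by 2. In Lemma \ref{twist}, pullback from $\K(J^\sigma)$ to $\K'(\Gamma)$ multiplies them by $2d^2$. So a rational multiple of our cycle induces an isometry $T(S)_\Q\cong T(Y)_\Q$.

Rational Hodge isometries between projective K3 surfaces are algebraic \cite{buskin,huybrechts}. Hence so is every Hodge isometry between $T(S)_\Q$ and the rational transcendental lattice of a projective K3 surface.
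\end{rmk*}

\section{Finite fields}\label{finite}

\subsection{Characteristic 2}
The following will replace Theorem \ref{key}.

\begin{prop}\label{two}
Let $k$ have characteristic 2, and let $C/k$ be a curve of genus one. Let $E$ be an elliptic curve of height one over $k(C)$ with $j(E)\ne0$, and let $L$ be its function field. Then $t(L)$ is a direct summand of a finite sum of transcendental motives of elliptic K3 surfaces.
\end{prop}

\begin{proof}
We use the equation of Section \ref{heightone}. As $j(E)\ne0$, the constant $a_1$ is non-zero. Scaling, and then translating $x$, we arrange that $a_1=1$ and $a_3=\alpha w$ with $\alpha\in k$. By \eqref{coeffs}, the field $L$ is the separable quartic extension of $F=k(x,s)$ defined by
\[ Q_1=y^2+(x+\alpha w)y+aw+f,\qquad Q_2=w^2+hw+g. \]
Here $a\in k[x,s]$ and $h\in k[s]$ have degree at most 1, while $f\in k[x,s]$ and $g\in k[s]$ have degree 3. The polynomial $f$ is monic in $x$, and $h\ne0$ because $C$ is smooth.

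We apply Lemma \ref{four}. The conic $Q_2$ is singular. Its lines are parametrised by the function field of $C\times\A^1$, so they contribute nothing. For the other four lines there are two cases.

\medskip
{\bf Case 1: $\alpha\ne0$.} Rescale $w$ so that $\alpha=1$. The partial derivatives of $Q_1+\lambda Q_2$ with respect to $y$ and $w$ vanish at $w=x$, $y=a+\lambda h$. So this conic is singular exactly when
\[ D:=(a+\lambda h)^2+x(a+\lambda h)+\lambda x^2+f+\lambda g \]
vanishes. The slopes $m$ of its two lines then satisfy $m^2+m=\lambda$.

Now argue as in Proposition \ref{pencil}. Either $t(L)=0$, or the plane cubic $D=0$ is smooth over $k(\lambda)$ and $t(L)\cong t(Y)$, where $Y$ is the twist of its Jacobian by $m^2+m=\lambda$. If the Jacobian is \eqref{weier}, then the twist has coefficients
\begin{equation}\label{as}
A_1,\qquad A_2+\lambda A_1^2,\qquad A_3,\qquad A_4,\qquad A_6+\lambda A_3^2.
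\end{equation}

All coefficients of $D$ have degree at most 2 in $\lambda$, and those of the monomials divisible by $x$ have degree at most 1. By (H2), every monomial in $A_i$ involves at least one of the latter. So (H1) gives $\deg A_i\le2i-1$. The coefficients \eqref{as} therefore have degrees at most $2,4,6,8,12$, and either $Y$ is a K3 surface or $t(Y)=0$.

\medskip
{\bf Case 2: $\alpha=0$.} Adding a constant multiple of $w$ to $y$, we arrange that $a\in k[s]$. Write
\[ f=x^3+f_1x^2+f_2x+f_3,\qquad f_j\in k[s],\quad\deg f_j\le j. \]
Each of the four lines has the form $y=mw+c$, and its residue field is $F(m,c)$. It is enough to show that $t(F(m,c))$ is zero or is the transcendental motive of an elliptic K3 surface.

On such a line $Q_1$ vanishes at both roots of $Q_2$, so it equals $m^2Q_2$. Comparing coefficients of $w$ gives
\begin{equation}\label{chord}
mx=a+m^2h,\qquad c^2+xc=f+m^2g.
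\end{equation}
If $m=0$ then $F(m,c)$ is the function field of a surface of degree at most 3, and we are done. Otherwise put $\lambda=m^2$ and $\ell=a+\lambda h$. Then $x=\ell/m$, so $F(m)=k(s,m)$. Set
\[ z=\frac cx+x+\frac{f_2}x,\qquad e=f_2^2+f_3+\lambda g. \]
The second equation of \eqref{chord} becomes $z^2+z=x^2+f_1+e/x^2$. Since $x^2=\ell^2/\lambda$, the function $Z=\lambda\ell z$ satisfies
\begin{equation}\label{quartic}
Z^2+\lambda\ell\,Z=\lambda\ell^4+\lambda^2f_1\ell^2+\lambda^3e.
\end{equation}
The field $F(m,c)=k(s,m,Z)$ is purely inseparable over $k(s,\lambda,Z)$, so by (a) they have the same transcendental motive.

Homogenising in $s$ makes \eqref{quartic} a model $Z^2+PZ=R$ over $k(\lambda)$. If it is singular then the motive vanishes by (b). Otherwise we may replace it by its Jacobian \eqref{weier}, by Lemma \ref{twist}. As $P$ and $R$ have degrees at most 3 and 6 in $\lambda$, (H1) gives $\deg A_i\le3i$.

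Choose homogeneous coordinates on the $s$-line, defined over $k$, in which the linear form $a$ is a multiple of a coordinate $\xi$. Give $\lambda$ weight 1 and $\xi$ weight $1/2$. Every term of $\ell$ has weight at least $1/2$. So every term of $P$ has weight at least $3/2$, and every term of $R$ has weight at least 3. By (H1) and (H2), the polynomial $A_i$ vanishes at $\lambda=0$ to order at least $3i/2-i/2=i$.

Thus the Jacobian has a Weierstrass equation whose coefficients $A_i/\lambda^i$ are polynomials of degree at most $2i$. Its minimal elliptic surface is a K3 surface or has vanishing transcendental motive.
\end{proof}

\subsection{Proof of Theorem \ref{TATE}}
Let $S$ be a smooth projective surface over $\F$, and let $k$ be an algebraic closure of $\F$. Let $T_l(S)\subset H^2(S_k,\Q_l(1))$ be the orthogonal complement of the divisor classes, where $l$ is a prime different from the characteristic. The Tate conjecture for $S$ says that $T_l(S)$ has no non-zero Galois invariants. It suffices to prove this after a finite extension of $\F$.

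Suppose that $t(S_k)$ is a direct summand of $\bigoplus_jt(Y_j)$, for finitely many elliptic K3 surfaces $Y_j$. These surfaces, their fibrations and the relevant cycles are all defined over a finite extension of $\F$. Over that extension, $T_l(S)$ is a subrepresentation of $\bigoplus_jT_l(Y_j)$. The latter has no invariants by \cite{asd}, so $S$ satisfies the Tate conjecture.

By Section \ref{sextics} and Theorem \ref{key}, this proves part (2).

For part (1), let $S$ be the minimal elliptic surface of $E$. The argument above applies to $S$ by Section \ref{heightone} in odd characteristic, and by Proposition \ref{two} in characteristic 2 when $j(E)\ne0$. If $j(E)=0$ then $E$ is isotrivial, so $S$ is dominated by a product of curves, and the Tate conjecture follows from Tate's theorem for such products \cite[Lecture 2]{ulmer}.

Finally, the Tate conjecture for $S$ implies both the finiteness of the Tate--Shafarevich group and the Birch and Swinnerton-Dyer conjecture for $E$, including the formula for the leading coefficient \cite[Lectures 1 and 3]{ulmer}. \qed

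\subsection{Outlook}\label{outlook}
We have not proved \eqref{partner} for all surfaces with $p_g=1$. The first cases that we do not reach have $K^2=2$: the torsion-free regular surfaces of \cite{cd}, and the surfaces with $q=1$. Proposition \ref{pencil} allows any rational base, and needs only that the curves \eqref{D} have genus at most one and that two auxiliary double covers have no transcendental motive. But we know of no presentation of these remaining surfaces in the form \eqref{conics} with those properties.

\end{document}
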